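\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled]{algorithm2e}
\usepackage{enumitem}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}
\setlist[enumerate]{label=(\arabic*),noitemsep}
\setlist[itemize]{noitemsep}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{open}{Open Problem}

\DeclareMathOperator{\RD}{ReachDiam}
\DeclareMathOperator{\Anc}{Anc}
\DeclareMathOperator{\Desc}{Desc}
\DeclareMathOperator{\low}{low}
\newcommand{\Ot}{\tilde O}
\newcommand{\qpl}{\operatorname{qpl}(n)}

\title{A Quasi-Polylogarithmic Approximation of Reachability Diameter\\
in Linear Time on Dense Graphs}
\author{Claude}
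\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reachability diameter ($\RD$) of a directed graph is its largest finite distance. For unweighted graphs, Bals, Blikstad, Dadush, Nazari, and Schmidt gave an $n^{1/2+o(1)}$-approximation in near-linear time. They asked for the best factor achievable in linear time, or in less than matrix multiplication time. Tierno and Yang improved the factor to $n^{1/3+o(1)}$.

We give a randomized $2^{O((\log\log n)^2)}$-approximation in $O(n^2)$ time, which is linear on dense graphs. The same method computes a shortcut set with hopbound $2^{O((\log\log n)^2)}$ in $O(n^2)$ time. For graphs with $m$ edges and any fixed $\eta>0$, we obtain the factor $(n^2/m)^{1/3+\eta}\,2^{O((\log\log n)^2)}$ in $\Ot(m)$ time. This improves on Tierno and Yang whenever $m\ge n^{1+\Omega(1)}$. We also show that any factor below $3$ is as hard as triangle detection, which was known for factors below $2$.

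The main tool replaces a graph on $x$ vertices by distance-preserving subgraphs on $x^{1-\Omega(1)}$ vertices. It loses only polylogarithmic factors, both in the total size of the adjacency matrices and in the length of a shortest path.
\end{abstract}

\section{Introduction}

The usual diameter of a directed graph is infinite as soon as one vertex fails to reach another. The following variant ignores such pairs, so it is informative on every graph. Its name comes from work on shortcut sets~\cite{HJS}, and Bals, Blikstad, Dadush, Nazari, and Schmidt~\cite{BBDNS} began the study of its computation.

\begin{definition*}[Reachability Diameter]
For a directed graph $G$, let $\RD(G)=\max\{d(u,v): d(u,v)<\infty\}$. A \emph{$c$-approximation} is a number $\hat D$ with $\RD(G)/c\le \hat D\le \RD(G)$.
\end{definition*}

\paragraph{Weighted and Unweighted Graphs.}
Bals et al.\ prove that, under the simplicial vertex hypothesis, weighted graphs admit no polynomial-factor approximation in time $O(n^{\omega-\varepsilon})$. For unweighted graphs, their lower bound in this time regime excludes only factors below $2$. Their algorithms give the exact value in $\Ot(n^\omega)$ time and an $n^{1/2+o(1)}$-approximation in $\Ot(m)$ time. Their Open Problem~1 asks for the best factor in linear time, and for the best factor in less than $n^\omega$ time.

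Tierno and Yang~\cite{TY} lowered the near-linear-time factor to $n^{1/3+o(1)}$. They also showed that, under the $3$-uniform hyperclique hypothesis, no near-linear-time algorithm achieves the factor $n^{2/15-\varepsilon}$ on all graphs. We show that dense graphs allow a far smaller factor.

\paragraph{Shortcut Sets.}
A \emph{shortcut set} with \emph{hopbound} $K$ is a set $H$ of reachable pairs such that $\RD(G\cup H)\le K$. Both near-linear-time algorithms above build on the shortcut construction of Jambulapati, Liu, and Sidford~\cite{JLS}, which refines that of Fineman~\cite{Fin}. For dense graphs, Ashvinkumar, Bernstein, Probst Gutenberg, and Saranurak~\cite{ABPS} reach hopbound $n^{(\omega-2)/(2\omega-2)+o(1)}$ in $\Ot(n^2)$ time. Kogan and Parter~\cite{KP} reach hopbound $O(\log n)$ in $\Ot(T^{\omega/2})$ time, where $T\le n^2$ is the size of the transitive closure. Unless $\omega=2$, these bounds lose a polynomial factor in either the hopbound or the time. This remains so under the recently announced bound $\omega\le 9/4$~\cite{OAI}.

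\paragraph{Our Approach.}
The pivot recursion of~\cite{JLS} partitions the vertices. To shrink the instances by a factor $k$, it may cut a path into about $\sqrt k$ pieces. We let instances overlap and control only the sum of their squared sizes. We then show that instances can be shrunk by a polynomial factor while cutting a path into only $O(\log^4 n)$ pieces. Each such step on $x$ vertices needs full searches from at most $x^{0.1}$ pivots. Coppersmith's rectangular matrix multiplication~\cite{Cop} advances all these searches together at almost the cost of reading the adjacency matrix. The recursion therefore has only $O(\log\log n)$ levels, and each level loses a polylogarithmic factor.

\section{Our Results}

We write $\qpl$ for a quantity bounded by $2^{O((\log\log n)^2)}=(\log n)^{O(\log\log n)}$. Graphs are unweighted unless we say otherwise. Our algorithms are randomized and correct with high probability. They do not depend on the value of $\omega$. Table~\ref{tab:algos} compares them with earlier work.

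\begin{table}[ht]
\centering
\begin{tabular}{llll}\toprule
\textbf{Approx.} & \textbf{Running time} & \textbf{Ref.} & \textbf{Technique}\\\midrule
exact & $\Ot(n^\omega)$ & \cite{BBDNS} & Matrix powers\\
$n^{1/2+o(1)}$ & $\Ot(m)$ & \cite{BBDNS} & Pivot recursion\\
$n^{1/3+o(1)}$ & $\Ot(m)$ & \cite{TY} & Pivot recursion, random ancestors\\\midrule
$\qpl$ & $O(n^2)$ & Thm.~\ref{thm:main} & Overlapping convex sets\\
$(n^2/m)^{1/3+\eta}\qpl$ & $\Ot(m)$ & Thm.~\ref{thm:density} & Pivot recursion and Thm.~\ref{thm:main}\\\bottomrule
\end{tabular}
\caption{Algorithms for $\RD$ in unweighted directed graphs. The constant $\eta>0$ is arbitrary.}
\label{tab:algos}
\end{table}

\subsection{Dense Graphs}

Our main result holds for all directed graphs, with or without cycles.

\begin{restatable}{theorem}{thmMain}\label{thm:main}
A $2^{O((\log\log n)^2)}$-approximation of $\RD$ can be computed in $O(n^2)$ time.
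\end{restatable}

This also explains the role of the weights in the main hardness theorem of~\cite{BBDNS}. If all weights lie in $[1,W]$, then ignoring them gives a $(W\cdot\qpl)$-approximation in $O(n^2)$ time. The reduction in~\cite[Theorem~1]{BBDNS} excludes the factor $c$ using only the weights $1$ and $3c+1$. So, if their hypothesis holds and $\omega>2$, the best factor in quadratic time is $W$, up to a factor $\qpl$.

The proof also gives the following.

\begin{restatable}{corollary}{corShortcut}\label{cor:shortcut}
A shortcut set with hopbound $2^{O((\log\log n)^2)}$ can be computed in $O(n^2)$ time.
\end{restatable}

On the hardness side, we raise the factor $2$ of~\cite{BBDNS} to $3$.

\begin{restatable}{theorem}{thmLb}\label{thm:lb}
If a better-than-$3$ approximation of $\RD$ on $n$-vertex DAGs can be computed in time $T(n)$, then triangles in $n$-vertex graphs can be detected in time $T(4n)+O(n^2)$.
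\end{restatable}

\subsection{Graphs of Any Density}

Running Theorem~\ref{thm:main} inside the pivot recursion gives a near-linear-time algorithm whose factor improves with the density.

\begin{restatable}{theorem}{thmDensity}\label{thm:density}
For every fixed $\eta>0$, an $(n^2/m)^{1/3+\eta}\,2^{O((\log\log n)^2)}$-approximation of $\RD$ can be computed in $\Ot(m)$ time.
\end{restatable}

This improves on~\cite{TY} for $m\ge n^{1+\Omega(1)}$. It gives no improvement for $m=n^{1+o(1)}$.

\subsection{Open Problems and Technical Challenges}

We do not determine the optimal factor in quadratic time. The gap between $3$ and $\qpl$ remains.

\begin{open}
Is there a constant-factor, or even a polylogarithmic, approximation of $\RD$ in $\Ot(n^2)$ time?
\end{open}

Our recursion has $\Theta(\log\log n)$ levels. To reach a polylogarithmic factor in this way, one would have to lose only a constant factor per level on average.

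\section{Preliminaries}

The input is a simple directed graph with $n$ vertices and $m$ edges. We discard isolated vertices and assume that $n$ is large. In particular, $1$ is always a valid lower estimate. Subroutines may run on graphs with up to $n^2$ vertices, but $\Ot$, $\qpl$ and ``with high probability'' (whp) always refer to $n$.

Write $u\le v$ if $u$ reaches $v$. This relation is reflexive and transitive. Put
\[
\Anc(v)=\{u:u\le v\},\qquad \Desc(u)=\{v:u\le v\},\qquad [u,v]=\Desc(u)\cap\Anc(v).
\]
A set $U$ is \emph{convex} if $[u,v]\subseteq U$ for all $u,v\in U$. A path with both ends in a convex set $U$ stays in $U$, so distances in $G[U]$ equal distances in $G$. Intersections of convex sets are convex. So is any subset of a convex set $U$ that is closed under taking ancestors in $U$, or under taking descendants in $U$. When we work inside $U$, the symbols $\Anc$ and $\Desc$ refer to $G[U]$.

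\emph{Cutting} a path means partitioning its vertices into subpaths. If a path with $\ell$ vertices is cut into $b$ subpaths and the longest has $e$ edges, then
\begin{equation}\label{eq:cut}
\max\{1,e\}\ge \ell/(2b).
\end{equation}

\paragraph{Sampling.}
Let $\lambda=\lceil C\log n\rceil$ for a large constant $C$. For a ground set $U$ of size $x$ and $0<\beta\le x$, a \emph{$\beta$-sample} is a list of $\lceil\lambda x/\beta\rceil$ independent uniform vertices of $U$. For a fixed set $X\subseteq U$, each of the following statements fails with probability $e^{-\Omega(\lambda)}$, by Chernoff bounds.
\begin{itemize}
\item If $|X|\ge\beta$, then the sample hits $X$.
\item If $|X|\le\beta$, then at most $2\lambda$ draws lie in $X$.
\item If $|X|>4\beta$, then more than $2\lambda$ draws lie in $X$.
\end{itemize}
We use these statements polynomially many times, always for sets that are independent of the sample. Hence they all hold whp, and we assume this in the proofs. An execution that exceeds its time bound is stopped.

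As in Cohen's size estimation~\cite{Coh}, samples let us count ancestors. For a convex set $W\subseteq U$, draw a fresh $\alpha$-sample. Let $\low(W,\alpha)$ be the set of $v\in W$ for which at most $2\lambda$ draws lie in $\Anc(v)\cap W$. This set is closed under taking ancestors in $W$, so it is convex. Moreover,
\begin{equation}\label{eq:low}
\{v\in W:|\Anc(v)\cap W|\le\alpha\}\subseteq\low(W,\alpha)\subseteq\{v\in W:|\Anc(v)\cap W|\le4\alpha\}.
\end{equation}

\paragraph{Rectangular Matrix Multiplication.}
We use one algebraic tool.

\begin{lemma}[Coppersmith~\cite{Cop}; see~\cite{Wil} for an exposition]\label{lem:mm}
Let $t\le x^{0.1}$. The Boolean product of an $x\times t$ and a $t\times x$ matrix can be computed in time $x^2\log^{O(1)}x$. The same holds for the product of a $t\times x$ and an $x\times x$ matrix.
\end{lemma}

The second shape follows from the first by the transposition principle. Over a prime field of order $\Theta(x)$ and larger than $x$, the algorithm is bilinear. For fixed $A$ it is thus a linear circuit for $B\mapsto AB$, and the reversed circuit computes $Y\mapsto A^{\mathsf T}Y$.

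\begin{corollary}[Batch search]\label{cor:batch}
Let a graph on $x$ vertices, at most $x^{0.1}$ sources, and an integer $h\ge1$ be given. In time $\Ot(hx^2)$ we can either find a pair at distance $h+1$, or compute $\Anc(s)$ and $\Desc(s)$ for every source $s$. In the second case, all finite distances from and to the sources are at most $h$.
\end{corollary}

\begin{proof}
One product with the adjacency matrix advances all breadth-first searches by one step. Run $h+1$ steps in each direction, and test whether the last step finds a new vertex.
\end{proof}

\subsection{Hypothesis for the Conditional Lower Bound}

\begin{hypothesis}[Triangle Detection]
For no $\varepsilon>0$ can a triangle in an undirected $n$-vertex graph be detected in time $O(n^{\omega-\varepsilon})$.
\end{hypothesis}

Under this hypothesis, Theorem~\ref{thm:lb} shows that factors below $3$ need time $n^{\omega-o(1)}$. Truly subcubic combinatorial triangle detection would give truly subcubic combinatorial Boolean matrix multiplication~\cite{VW}. So the theorem also gives an $n^{3-o(1)}$ bound for combinatorial algorithms under the combinatorial BMM hypothesis used in~\cite{BBDNS}.

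\section{Dense Graphs}

We first prove the lower bound. The algorithm then takes four steps.
\begin{enumerate}
\item Cut a path into few pieces, each of which has few ancestors in a set defined by two pivots (Lemma~\ref{lem:thin}).
\item Cover a set whose vertices have few ancestors by small convex sets (Lemma~\ref{lem:peel}).
\item Combine these into a recursion that handles small diameters (Lemma~\ref{lem:decomp} and Theorem~\ref{thm:core}).
\item Reduce large diameters to small ones (Lemma~\ref{lem:scale}), and remove the overhead in the running time.
\end{enumerate}

\subsection{Lower Bound}

We add a fourth layer to the three-layer reduction of~\cite{BBDNS}.

\thmLb*

\begin{proof}
Given an undirected graph, create four copies $v_1,\dots,v_4$ of each vertex $v$, with these edges:
\begin{itemize}
\item $u_i\to v_{i+1}$ for $i\in\{1,2,3\}$, if $u$ and $v$ are adjacent;
\item $u_i\to v_{i+2}$ for $i\in\{1,2\}$, if $u$ and $v$ are equal or non-adjacent;
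\item $u_1\to v_4$, if $u\ne v$.
\end{itemize}
A two-edge path from $u_1$ to $w_4$ passes through a copy of a vertex adjacent to exactly one of $u$ and $w$. It therefore exists only if $u\ne w$.

If $uvw$ is a triangle, then $u_1\to v_2\to w_3\to u_4$ is a path. There is no shorter path from $u_1$ to $u_4$, so the reachability diameter is $3$.

Suppose there is no triangle. In a path $u_i\to v_{i+1}\to w_{i+2}$, the vertices $u$ and $w$ are equal or non-adjacent, so $u_i\to w_{i+2}$ is an edge. Every other two-edge path leads from some $u_1$ to some $w_4$ with $u\ne w$, and then $u_1\to w_4$ is an edge. Thus the DAG is transitive and its reachability diameter is $1$.
\end{proof}

\subsection{Removing Ancestors with Two Pivots}

Fix a convex set $U$ of size $x$, and let $k$ be at least a sufficiently large constant.

\begin{definition}[Thinnable pair]\label{def:thin}
A pair $u\le v$ in $U$ is \emph{thinnable} if there are sets $Y,Z\subseteq U$, each of size at least $x/k^2$, with the following property. For all $y\in Y$ and $z\in Z$, some
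\[
W\in\{\,U,\ \Desc(y),\ \Desc(y)\setminus\Anc(z)\,\}
\]
contains $u$ and $v$ and satisfies $|\Anc(v)\cap W|\le x/k$.
\end{definition}

The next lemma is the combinatorial core of the algorithm. If one pivot $y$ does not suffice, then almost every ancestor of the path reaches many later ancestors of the path. We use this to find a second pivot $z$ that removes almost all remaining ancestors at once. The final step is the pigeonhole argument familiar from Bogolyubov-type lemmas in additive combinatorics.

\begin{lemma}\label{lem:thin}
There is an integer $M=O(\log^2k)$ such that the following holds. If $u_0\le u_1\le\dots\le u_M$ lie in $U$ and $|[u_0,u_M]|\le x/k^2$, then some pair $(u_i,u_{i+1})$ is thinnable.
\end{lemma}

\begin{proof}
Put $t=\lceil\log_{8/7}(2k)\rceil$, $q=2t+1$ and $M=tq+2$. Suppose that no pair $(u_i,u_{i+1})$ is thinnable. Then for each $i<M$ the set
\[
E_i=\{w\in U: w\le u_i,\ |[w,u_{i+1}]|\le x/k\}
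\]
has fewer than $x/k^2$ elements. Otherwise $Y=E_i$ and $Z=U$ would satisfy Definition~\ref{def:thin} with $W=\Desc(y)$. Let $E=[u_0,u_M]\cup\bigcup_{i<M}E_i$. Since $k$ is large, $|E|\le(M+1)x/k^2\le x/(2k)$.

Write $D_j(w)=[w,u_j]\setminus E$, and note that $w\le w'$ implies $D_j(w')\subseteq D_j(w)$. By the definition of $E_i$,
\begin{equation}\label{eq:fat}
|D_j(w)|\ge x/(2k)\qquad\text{whenever } w\notin E,\ w\le u_i\text{ and } i<j\le M.
\end{equation}

\emph{First descent.} As $(u_0,u_1)$ is not thinnable, $|\Anc(u_1)|>x/k$. So there is a vertex $p\le u_1$ outside $E$. Start with this $p$ and $i=1$. While some $p'\in D_{i+q}(p)$ has $|D_M(p')|<\frac78|D_M(p)|$, replace $(p,i)$ by $(p',i+q)$. This preserves $p\notin E$ and $p\le u_i$. After $t$ replacements we would have $i=tq+1<M$ and $|D_M(p)|<(7/8)^tx\le x/(2k)$, contrary to~\eqref{eq:fat}. So the process stops earlier. With $j=i+q$ we then have $j<M$, and
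\begin{equation}\label{eq:first}
\text{every vertex of $D_j(p)$ reaches at least $7/8$ of $D_M(p)$.}
\end{equation}

\emph{Second descent.} Start with $(r,\ell)=(p,i)$. While some $r'\in D_{\ell+2}(r)$ has $|D_j(r')|<\frac12|D_j(r)|$, replace $(r,\ell)$ by $(r',\ell+2)$. This preserves $r\notin E$ and $p\le r\le u_\ell$. After $t$ replacements we would have $\ell=i+2t<j$ and $|D_j(r)|<2^{-t}x\le x/(2k)$, again contrary to~\eqref{eq:fat}. So the process stops with $\ell+2<j$, and
\begin{equation}\label{eq:second}
\text{every vertex of $D_{\ell+2}(r)$ reaches at least half of $D_j(r)$.}
\end{equation}

\emph{The pivots.} Let $Y=D_{\ell+1}(r)$. Let $Z$ be the set of vertices of $D_M(p)$ that are reached by more than half of $D_j(r)$. Since $D_j(r)\subseteq D_j(p)$, property~\eqref{eq:first} shows that at most $1/8$ of the pairs $(w,z)\in D_j(r)\times D_M(p)$ have $w\not\le z$. Hence $Z$ contains at least $3/4$ of $D_M(p)$. By~\eqref{eq:fat}, both $Y$ and $Z$ have at least $3x/(8k)\ge x/k^2$ elements.

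Fix $y\in Y$ and $z\in Z$, and let $W=\Desc(y)\setminus\Anc(z)$. None of $u_0,\dots,u_M$ reaches $z$, because $z\le u_M$ and $z\notin[u_0,u_M]$. As $y\le u_{\ell+1}$, the set $W$ contains $u_{\ell+1}$ and $u_{\ell+2}$.

By~\eqref{eq:second}, each $w\in D_{\ell+2}(r)$ reaches at least half of $D_j(r)$, while more than half of $D_j(r)$ reaches $z$. These two subsets intersect, so $w\le z$. Therefore
\[
\Anc(u_{\ell+2})\cap W\subseteq[r,u_{\ell+2}]\setminus\Anc(z)\subseteq E.
\]
So $(u_{\ell+1},u_{\ell+2})$ is thinnable, a contradiction.
\end{proof}

\begin{corollary}\label{cor:thin}
Let $v_0,\dots,v_L$ be a path in $G[U]$ with $|[v_0,v_L]|\le x/k^2$. It can be cut into at most $M$ subpaths, each of which is a single vertex or has thinnable endpoints.
\end{corollary}

\begin{proof}
Let $a_0=0$. Let $a_{i+1}$ be the least $b>a_i$ for which $(v_{a_i},v_b)$ is not thinnable, if there is one. Start a new subpath at each $v_{a_i}$. By minimality, every subpath has the required form. If $a_M$ existed, then $v_{a_0},\dots,v_{a_M}$ would contradict Lemma~\ref{lem:thin}.
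\end{proof}

\subsection{From Few Ancestors to Small Sets}

The following is the alternating peeling procedure of Kogan and Parter~\cite{KP}. We prove it in the form we need.

\begin{lemma}[Peeling]\label{lem:peel}
Let $W\subseteq U$ be convex, where $|U|=x$. Suppose that every vertex of $W$ has at most $\beta$ ancestors in $W$, with $1\le\beta\le x$. Given the adjacency lists of $G[W]$, we can compute in time $O(\lambda x\beta)$ a family of convex subsets of $W$, with their adjacency matrices, such that whp:
\begin{enumerate}
\item every member has at most $\beta$ vertices;
\item the squared sizes of the members sum to $O(\lambda x\beta)$;
\item every path in $G[W]$ can be cut into at most $1+\log_2\beta$ subpaths, each inside a member.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_0=W$ and $\beta_r=\beta/2^r$. Run one round for each $r=0,1,\dots$ with $\beta_r\ge1$. In round $r$, draw a $(\beta_r/2)$-sample. For each sampled $s\in W_r$, output $\Anc(s)\cap W_r$ if $r$ is even, and $\Desc(s)\cap W_r$ if $r$ is odd. Delete all output vertices to obtain $W_{r+1}$. All these sets are convex.

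We claim that within $W_r$, every vertex has at most $\beta_r$ ancestors if $r$ is even, and at most $\beta_r$ descendants if $r$ is odd. This holds for $r=0$. In an even round, a vertex with at least $\beta_r/2$ descendants in $W_r$ has a sampled one, so it is deleted. Odd rounds are symmetric, which proves the claim. Every vertex is its own ancestor and descendant, so nothing remains after the last round.

Round $r$ thus outputs $O(\lambda x/\beta_r)$ sets of size at most $\beta_r$. This gives (1) and (2). Each set is found by a search in $G[W_r]$ that scans only edges inside the set. Deleting the output vertices takes time $O(x\beta_r)$, as $G[W_r]$ has at most $x\beta_r$ edges. So round $r$ takes time $O(\lambda x\beta_r)$.

An even round deletes a prefix of any path in $G[W_r]$. An output set that contains the last vertex of this prefix contains the whole prefix. Likewise, an odd round deletes a suffix that lies in one output set. This gives (3).
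\end{proof}

\subsection{The Recursive Decomposition}

There are about $k^4$ pivot pairs to try, and Lemma~\ref{lem:thin} reduces the number of ancestors only by a factor $k$. We cannot afford to peel all the resulting sets. We therefore keep only those vertices for which the reduction is by a factor of about $k^4$. A piece of the path with more ancestors than that has a randomly sampled ancestor, which can replace both pivots. The rarity of these sampled ancestors then pays for the size of the sets they define.

\begin{algorithm}[ht]
\textbf{Input:} A convex set $U$ with $x\ge\lambda^{200}$ vertices. Put $k=x^{1/200}$ and $\alpha_0=x/k^4$.

\textbf{Output:} Pivots $S$ and a family $\mathcal F$ of convex subsets of $U$.
\begin{enumerate}
\item Draw an $(x/k^2)$-sample $S$. Let $\mathcal W$ be the list consisting of $U$, all sets $\Desc(y)$, and all sets $\Desc(y)\setminus\Anc(z)$, for $y,z\in S$.
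\item For each $W\in\mathcal W$, create the \emph{job} $(W,\alpha_0)$.
\item For each $\alpha\in\{2\alpha_0,4\alpha_0,8\alpha_0,\dots\}$ with $\alpha<2x/k$, draw an $(\alpha/2)$-sample $S_\alpha$. Create the job $(\Desc(y),\alpha)$ for each $y\in S_\alpha$.
\item For each job $(W,\alpha)$, peel $\low(W,\alpha)$ with $\beta=4\alpha$. Put all resulting sets into $\mathcal F$.
\end{enumerate}
\caption{One level of the decomposition.}\label{alg:decomp}
\end{algorithm}

\begin{lemma}\label{lem:decomp}
Let the adjacency matrix of $G[U]$ and an integer $h\ge1$ be given. In time $\Ot(hx^2)$ we can either find a pair at distance $h+1$, or execute Algorithm~\ref{alg:decomp}. In the second case we obtain $\Anc(s)$ and $\Desc(s)$ for all $s\in S$, and all finite distances in $G[U]$ from and to these pivots are at most $h$. Moreover, whp:
\begin{enumerate}
\item every member of $\mathcal F$ has at most $x^{399/400}$ vertices;
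\item $\sum_{U'\in\mathcal F}|U'|^2=O(\lambda^3x^2)$;
\item every $u$--$v$ path in $G[U]$ with $[u,v]\cap S=\emptyset$ can be cut into $O(\lambda^4)$ subpaths, each of which is a single vertex or lies in a member of $\mathcal F$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Sizes.} By~\eqref{eq:low}, Lemma~\ref{lem:peel} applies to every job. Each member of $\mathcal F$ has at most $4\alpha\le8x/k\le x^{399/400}$ vertices. A job $(W,\alpha)$ contributes $O(\lambda x\alpha)$ to the sum in (2). Step~(2) of the algorithm creates $O(\lambda^2k^4)$ jobs with $\alpha=x/k^4$. Step~(3) creates $O(\lambda x/\alpha)$ jobs for each of $O(\lambda)$ values of $\alpha$. Each of the two steps therefore contributes $O(\lambda^3x^2)$.

\emph{Paths.} Fix sets $Y,Z$ for every thinnable pair. Whp, $S$ hits all these sets, and also every set $[u,v]$ of size more than $x/k^2$. By Corollary~\ref{cor:thin}, a path as in (3) can be cut into $O(\lambda^2)$ subpaths that are single vertices or have thinnable endpoints. Let $Q$ be a subpath of the second kind. Some $W\in\mathcal W$ satisfies Definition~\ref{def:thin} for its endpoints. This $W$ is convex, so it contains $Q$. The function $a(w)=|\Anc(w)\cap W|$ is nondecreasing along $Q$ and is at most $x/k$.

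Cut $Q$ into the part where $a(w)\le\alpha_0$, and the $O(\lambda)$ parts where $\alpha/2<a(w)\le\alpha$, with $\alpha$ as in step~(3). The first part lies in $\low(W,\alpha_0)$ by~\eqref{eq:low}. Consider any other part. Its first vertex has more than $\alpha/2$ ancestors in $W$. As $S_\alpha$ is independent of $\mathcal W$, it contains such an ancestor $y$. For every $w$ in this part, convexity of $W$ gives
\[
\Anc(w)\cap\Desc(y)=[y,w]\subseteq\Anc(w)\cap W.
\]
The last set has at most $\alpha$ elements, so the part lies in $\low(\Desc(y),\alpha)$. Thus every part lies in a set that is peeled. Peeling cuts it into $O(\lambda)$ subpaths, which proves (3).

\emph{Running time.} Let $N=O(\lambda^2k^4)$ be the number of jobs. Since $\lambda\le k$, we have $N=O(k^6)$. Call a peeling round \emph{early} if $\beta_r>x/N^2$. The early rounds of one job sample $O(\lambda N^2)$ vertices, and its $\low$ operation samples $O(\lambda k^4)$ vertices. Together with $S$ and the samples $S_\alpha$, this makes $O(k^{19})$ vertices over all jobs, which is at most $k^{20}=x^{0.1}$.

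All these samples come from $U$ and have sizes known in advance. So we draw them at the start and apply Corollary~\ref{cor:batch} once. If it finds a pair at distance $h+1$, we stop. Otherwise we know the ancestors and descendants of every sampled vertex. Forming the jobs, computing the $\low$ sets and running the early rounds now takes $O(x)$ time per job and per sampled vertex.

It remains to run the later rounds. At the start of its first later round, each job has a residual set $W_r$ that spans at most $x\beta_r\le x^2/N^2$ edges. Hence at most $x^2/N$ edges of $G[U]$ lie inside some residual set. Let $A$ be the $x\times N$ incidence matrix between vertices and residual sets. The Boolean product $AA^{\mathsf T}$ identifies exactly these edges, and Lemma~\ref{lem:mm} computes it in time $\Ot(x^2)$. For each such edge we scan all $N$ residual sets. This builds all their adjacency lists in time $O(x^2)$. The later rounds then run as in Lemma~\ref{lem:peel}, in total time $O(\lambda^3x^2)$. By (2), this also bounds the time to write down the adjacency matrices of all members of $\mathcal F$.
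\end{proof}

We now apply the decomposition recursively.

\begin{theorem}\label{thm:core}
There is an integer $K=\qpl$ with the following property. Let a graph $F$ on $x\le n^2$ vertices and an integer $h\ge1$ be given. In time $O(hKx^2)$ we can either certify that $\RD(F)>h$, or compute a set $H$ of pairs at distance at most $h$ such that whp $\RD(F\cup H)\le K$. In the second case, $\RD(F)\le hK$ whp.
\end{theorem}

\begin{proof}
Start with $U=V(F)$. If $|U|<\lambda^{200}$, run a breadth-first search from every vertex of $U$ and add all reachable pairs to $H$. This takes time $O(|U|^3)=\Ot(|U|^2)$. Otherwise apply Lemma~\ref{lem:decomp}. For each $s\in S$, add to $H$ the pairs $(u,s)$ with $u\in\Anc(s)$ and the pairs $(s,v)$ with $v\in\Desc(s)$. Then recurse on every member of $\mathcal F$. Stop as soon as a finite distance greater than $h$ is found. All instances are convex, so this is a distance in $F$.

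The logarithm of the instance size shrinks by a factor $399/400$ per level. So the depth is $J=O(\log\log n)$. The squared sizes at depth $j$ sum to at most $(O(\lambda^3))^jx^2$. The total time is therefore $hx^2\lambda^{O(J)}$.

Let $q=O(\lambda^4)$ bound the number of subpaths in Lemma~\ref{lem:decomp}(3). We claim that in an instance of height $j$, every pair $u\le v$ is joined by a path of at most $(2q)^j$ edges in $F\cup H$. This is clear for $j=0$. Let $j\ge1$. If $[u,v]$ contains a pivot of $S$, then two edges suffice. Otherwise, cut a $u$--$v$ path as in the lemma and apply induction to each subpath. This uses at most $q(2q)^{j-1}+q\le(2q)^j$ edges. So $K=\lambda^{O(J)}$ suffices. The last assertion follows by expanding each edge of $H$ into a path of at most $h$ edges.
\end{proof}

\subsection{Large Diameters and Quadratic Time}

The time in Theorem~\ref{thm:core} grows with $h$, so we first scale distances down. We use weight rounding in the style of Klein and Subramanian~\cite{KS}, and we compute shortcuts in a shallow layered graph, as in~\cite{KP}; see also~\cite{HJS}. Let $L=\lceil\log_2n\rceil$, and let $K$ be as in Theorem~\ref{thm:core}.

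\begin{lemma}\label{lem:scale}
Let $G$ have $x\le n$ vertices. In time $x^2\qpl$ we can compute graphs $G_0,\dots,G_L$ on $V(G)$ such that whp:
\begin{enumerate}
\item every edge $(u,v)$ of $G_r$ has $d_G(u,v)\le3\cdot2^r$;
\item if $d_G(u,v)\le2^r$, then $G_r$ has a $u$--$v$ path with at most $K$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_r=(2+2/L)^r$, so that $w_r\le3\cdot2^r$ for $r\le L$. We give each edge $(u,v)$ of $G_r$ a positive weight between $d_G(u,v)$ and $w_r$. We also require the path in (2) to have weight at most $w_r$. The graph $G_0=G$ with unit weights has these properties.

Given $G_r$, put $\delta=w_r/(KL)$ and $B=2KL+2K$, so that $B\delta=w_{r+1}$. Build a DAG $X$ on $V(G)\times\{0,\dots,B\}$. For each edge $(u,v)$ of weight $w$, it has all edges $(u,t)\to(v,t+\lceil w/\delta\rceil)$ that stay in range. The DAG has $x(B+1)\le n^2$ vertices, and $\RD(X)\le B$. So Theorem~\ref{thm:core} with $h=B$ returns a shortcut set $H$ with hopbound $K$, in time $x^2\qpl$. For each edge $(u,t)\to(v,t')$ of $X\cup H$ with $u\ne v$, give $G_{r+1}$ an edge $(u,v)$ of weight $(t'-t)\delta$. Among parallel edges keep the lightest.

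Such an edge comes from a $u$--$v$ walk in $G_r$ of weight at most $(t'-t)\delta$. Its weight therefore lies between $d_G(u,v)$ and $B\delta=w_{r+1}$.

Now let $d_G(u,v)\le2^{r+1}$. Splitting a shortest path in the middle shows that $G_r$ has a $u$--$v$ walk with at most $2K$ edges and weight at most $2w_r$. This walk lifts to a path in $X$ from $(u,0)$ to some $(v,t)$ with $t\le2w_r/\delta+2K=B$. In $X\cup H$, these two vertices are joined by at most $K$ edges. Projecting to $G_{r+1}$ gives a $u$--$v$ path with at most $K$ edges and weight at most $t\delta\le w_{r+1}$.
\end{proof}

\thmMain*

\begin{proof}
We first treat a graph $G$ on $x\le n$ vertices in time $x^2\qpl$. If it has no edge, return $0$. Otherwise compute $G_0,\dots,G_L$ and regard them as unweighted. By Lemma~\ref{lem:scale}, each has the same reachability relation as $G$. Run Theorem~\ref{thm:core} on each $G_r$ with $h=K$.
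\begin{itemize}
\item If it certifies $\RD(G_r)>K$, then $\RD(G)>2^r$ by Lemma~\ref{lem:scale}(2).
\item If not, then $\RD(G_r)\le K^2$, so $\RD(G)\le3\cdot2^rK^2$ by Lemma~\ref{lem:scale}(1).
\end{itemize}
The second case occurs for $r=L$. Take the least $r$ for which it occurs, and return $\max\{1,2^{r-1}\}$. This is a $6K^2$-approximation. Let $\Gamma=\qpl$ be such that the time used is at most $\Gamma x^2$.

To remove the factor $\Gamma$ from the time, we split a topological order into blocks, as in~\cite{KP}. Compute the strongly connected components in topological order. Every component with more than $x/\Gamma$ vertices forms a \emph{large} block. Greedily group consecutive remaining components into \emph{small} blocks of at most $2x/\Gamma$ vertices. This gives $O(\Gamma)$ blocks, all convex.

In a large block, a forward and a backward search from one vertex give a $2$-approximation, by the triangle inequality. In a small block, run the algorithm above. The squared sizes of the small blocks sum to at most $2x^2/\Gamma$, so the total time is $O(x^2)$. Return the largest estimate, or $1$ if that is larger. By convexity, this is at most $\RD(G)$. The blocks cut a longest shortest path into $O(\Gamma)$ subpaths. By~\eqref{eq:cut}, the result is an $O(\Gamma K^2)$-approximation.
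\end{proof}

The proof shows that a graph on any number $x\le n$ of vertices is handled in time $O(x^2)$, with factor $\qpl$ and with high probability in $n$. We use this form in Section~\ref{sec:density}.

\corShortcut*

\begin{proof}
Use the same blocks. In a large block, join one vertex to all others in both directions. In a small block, add the edges of its graph $G_L$. Then a path needs at most $K$ edges inside each of the $O(\Gamma)$ blocks.
\end{proof}

\section{Graphs of Any Density}\label{sec:density}

We run the pivot recursion of~\cite{JLS} and apply Theorem~\ref{thm:main} to a few random instances. The idea of measuring a fragment of the path before the recursion has resolved it is due to Tierno and Yang~\cite{TY}.

\subsection{The Pivot Recursion}

Let $\rho=\lambda^c$ for a constant $c\ge1$ chosen below, and let $x_r=n/\rho^r$. The only \emph{cell} at level $0$ is $V(G)$. In each cell at level $r$, every vertex independently becomes a pivot with probability $p_r=\min\{1,\lambda/x_{r+1}\}$. Run a forward and a backward breadth-first search from each pivot inside the cell. Delete all vertices that are strongly connected to a pivot. Group the others by the set of pivots they reach and the set of pivots that reach them. The groups are the cells at level $r+1$. They are convex, because both sets of pivots change monotonically along any path. No vertex survives once $p_r=1$, so the number of levels is $R=O(\log n)$.

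Fix a path $P$ and define a tree of \emph{fragments}. The root is $P$. A fragment with endpoints $u,v$ is \emph{bridged} if $[u,v]$ contains a pivot of its cell, and in that case it is a leaf. Otherwise none of its vertices is deleted, and its children are its nonempty intersections with the cells of the next level. By convexity, the fragments of one level are subpaths that lie in distinct cells.

The next lemma is a variant of the analysis in~\cite{Fin,JLS}. We include a proof.

\begin{lemma}\label{lem:jls}
Whp the following hold.
\begin{enumerate}
\item Within its cell at level $r$, every vertex has at most $x_r$ ancestors and at most $x_r$ descendants. The recursion takes time $\Ot(m)$.
\item For some $b=O(\lambda\rho)$, every fragment has at most $b$ children and at most $b$ grandchildren.
\end{enumerate}
\end{lemma}

\begin{proof}
Whp, any fixed set of more than $x_{r+1}$ vertices at level $r$ contains a pivot, and any fixed set of $O(x_r)$ vertices contains $O(\lambda\rho)$ pivots.

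(1) The bound is trivial at level $0$. List the descendants of a vertex $v$ in its level-$r$ cell in topological order of their components. If there are more than $x_{r+1}$, then one of the first $\lfloor x_{r+1}\rfloor+1$ is a pivot $s$. A descendant that stays in the cell of $v$ reaches $s$ and is not strongly connected to it. So it precedes $s$ in the list. Ancestors are symmetric. It follows that each vertex is visited by $O(\lambda\rho)$ searches per level, which gives the time bound.

(2) For a fragment $Q$ at level $r$ with endpoints $u,v$, let $T(Q)=\Anc(v)\cup\Desc(u)$, taken within its cell. Then $|T(Q)|\le2x_r$. Only pivots in $T(Q)$ cut $Q$, each in at most two places. So $Q$ has $O(\lambda\rho)$ children.

Let $Q$ be unbridged, so that $p_r<1$ and $x_{r+1}>1$. We claim that the disjoint sets $T(Q')$ of its children $Q'$ have total size $O(x_{r+1})$. They then contain $O(\lambda\rho)$ pivots of level $r+1$, so $Q$ has $O(\lambda\rho)$ grandchildren.

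The set $[u,v]$ contains no pivot, so it has at most $x_{r+1}$ vertices. Next consider $A=\Anc(v)\setminus[u,v]$. For $w\in A$, let $e(w)$ be the first vertex of $Q$ that $w$ reaches. If $w\in T(Q')$, then $w$ and $e(w)$ lie in the same new cell, by convexity. Say that $s$ \emph{separates} $w$ if exactly one of $w,e(w)$ reaches $s$, or exactly one of them is reached by $s$.

Take distinct $s,w\in A$, with $e(s)$ not after $e(w)$ on $Q$. If $s\not\le w$, then $s$ separates $w$, since $s\le e(w)$. If $s\le w$, then $w$ separates $s$, since $e(s)\le w$ would put $w$ in $[u,v]$. So in every pair, one vertex separates the other. By counting pairs, at most $2x_{r+1}+1$ vertices of $A$ are separated by at most $x_{r+1}$ vertices. Every other vertex of $A$ is separated by a pivot, and so lies in no $T(Q')$. The set $\Desc(u)\setminus[u,v]$ is symmetric. This proves the claim.
\end{proof}

\subsection{Sampling Cells}

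\thmDensity*

\begin{proof}
Take $b\ge\rho$ as in Lemma~\ref{lem:jls}, and choose the constant $c$ so that $b\le\rho^{1+\eta}$. Let $r_0$ be the least integer with $\rho^{3r_0/2}\ge n^2/m$, and put $t=b^{\lceil r_0/2\rceil}$. Then
\[
\rho^{r_0/2}\le t\le(n^2/m)^{1/3+\eta}\log^{O(1)}n.
\]
Run the pivot recursion. Select each cell at each level $r\ge r_0$ independently with probability $\min\{1,\lambda/t\}$. Apply Lemma~\ref{lem:peel} to each selected cell $W$, with $U=W$ and $\beta=\min\{x_r,|W|\}$. Run Theorem~\ref{thm:main} on every resulting set. Return the maximum of $1$, these estimates, and the distances found from and to the pivots. All sets are convex, so the result is at most $\RD(G)$.

\emph{Running time.} A selected cell $W$ costs $O(\lambda|W|x_{r_0})$. The expected cost per level is thus $O(\lambda^2nx_{r_0}/t)=O(\lambda^2n^2/\rho^{3r_0/2})=O(\lambda^2m)$.

\emph{Correctness.} Let $P$ be a shortest path with $D=\RD(G)$ edges. Call a fragment \emph{long} if it has at least $\ell=(D+1)/(2Rtb)$ vertices, and \emph{short} otherwise. If a long fragment is bridged, then one of the two searches from the bridging pivot finds a distance of at least $(\ell-1)/2$, by the triangle inequality.

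Suppose that no long fragment is bridged. The root is long, and all fragments of the last level are bridged. So the short children of long fragments cover $P$. If every level had at most $t$ long fragments, these children would have at most $Rtb\ell<D+1$ vertices in total. Hence some level has more than $t$ long fragments.

By Lemma~\ref{lem:jls}(2), each level up to $r_0$ has at most $t$ fragments, so this level lies beyond $r_0$. Its fragments lie in distinct cells, so whp the cell of a long fragment is selected. Peeling cuts that fragment into $O(\log n)$ subpaths. By~\eqref{eq:cut} and Theorem~\ref{thm:main}, the result is at least $\ell/\qpl$.

In both cases we obtain a $(t\cdot\qpl)$-approximation. To make the time bound worst-case, stop a run after four times the bound on its expected time, and return the best result of $O(\log n)$ independent runs.
\end{proof}

\end{document}
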